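\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\M}{\overline{\mathcal{M}}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\X}{\mathfrak{X}}
\newcommand{\U}{\mathfrak{U}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\fQ}{\mathfrak{Q}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\IX}{\overline{I}X}
\newcommand{\br}{\mathbf{r}}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\gl}{\mathrm{gl}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\cev}{\check{\mathrm{ev}}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\im}{Im}

\newtheorem{theorem}{Theorem}[section]
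\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Higher-genus quasimap wall-crossing for algebraic stacks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the wall-crossing formula of Ciocan-Fontanine and Kim, in every genus, for any polarized quasi-smooth algebraic stack whose quasimap spaces are proper, and we determine exactly when they are proper. No presentation as a quotient is required. The targets covered include stacks with projective good moduli spaces and moduli spaces of Bridgeland-stable complexes. We also lift the formula, at each wall, to an identity that holds before rational tails are contracted. The proof uses no master space: it deduces wall-crossing from the splitting axiom.
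\end{abstract}

\maketitle

\section{Introduction}

Quasimap theory was developed by Ciocan-Fontanine, Kim, and Maulik \cite{CFKM} and extended to orbifolds in \cite{CCK}. It counts curves in a GIT quotient $X=[W^{\mathrm s}/G]$ by allowing them to meet the unstable part of the stack $\X=[W/G]$ at finitely many basepoints. A stability parameter $\epsilon$ bounds the lengths of the basepoints by $1/\epsilon$, and $\epsilon=\infty$ gives the Gromov--Witten theory of $X$. Ciocan-Fontanine and Kim \cite{CFK} conjectured that the virtual cycles satisfy, in every genus,
\begin{multline}\label{WC}
\rho_*[\M^\epsilon_{g,n}(\X,\beta)]^{\vir}=\\
\sum_{\beta_0+\dots+\beta_k=\beta}\frac1{k!}\,b_{\vec\beta*}c_*\rho_*\Big(\prod_{i=1}^k\ev_{n+i}^*\mu_{\beta_i}(-\psi_{n+i})\cap[\M^\infty_{g,n+k}(\X,\beta_0)]^{\vir}\Big).
\end{multline}
Here $\beta_1,\dots,\beta_k$ have positive degree at most $1/\epsilon$, and the polynomials $\mu_\beta(z)$ are read off from the $I$-function. The map $\rho$ takes a quasimap to the induced quasimap to projective space, where $c$ contracts rational tails and $b_{\vec\beta}$ turns the last $k$ markings into basepoints.

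Ciocan-Fontanine and Kim proved \eqref{WC} for complete intersections in projective space. Clader, Janda, and Ruan \cite{CJR} gave a second proof, for $n\ge1$, by localization on a twisted graph space. Zhou \cite{Zhou} then proved it whenever $W$ is an affine variety with lci singularities, $G$ is reductive, and $W^{\mathrm s}=W^{\mathrm{ss}}$ is smooth.

The definition of a quasimap, however, uses only an open embedding $X\subset\X$ and a line bundle that gives each basepoint positive length. We call such data a \emph{polarized stack} (Definition~\ref{def:pol}). Many moduli spaces come with data of this kind that are far from an affine quotient. For instance, a moduli space of Bridgeland-stable complexes lies in the stack of all objects of a heart, which in general is not quasi-compact and has no good moduli space. Our main result is that \eqref{WC} needs no GIT.

\begin{theorem}[See Theorem \ref{thm:main}]\label{thm:A}
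Formula \eqref{WC} holds in every genus, with any number of markings, for every quasi-smooth polarized stack whose spaces of $\epsilon$-stable quasimaps are proper.
\end{theorem}

The two hypotheses are the ones that give meaning to the formula: the first provides the virtual cycles, and the second their pushforwards. The second can be tested on small objects.

\begin{theorem}[See Theorem \ref{thm:proper}]\label{thm:B}
The spaces of $\epsilon$-stable quasimaps to a polarized stack are all proper if and only if the following hold in degrees and lengths at most $1/\epsilon$: the fixed loci defining the $I$-function are proper, every quasimap $u(w)$ from $\PP^1$ has a limit $\lim_{t\to\infty}u(tw)$, and every germ $u(w)$ of a basepoint has a limit $\lim_{t\to0}u(tw)$.
\end{theorem}

In particular, boundedness in higher genus need not be checked separately. We verify the criterion for two classes of targets.

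\begin{theorem}[See Propositions \ref{prop:gms} and \ref{prop:bridgeland}]\label{thm:C}
The quasimap spaces are proper for every $\epsilon$, and so \eqref{WC} holds whenever the target is quasi-smooth, in the following cases:
\begin{enumerate}
\item $\X$ has a projective good moduli space, and $X$ is a relative semistable locus that is Deligne--Mumford.
\item $X$ is a Bridgeland moduli space as in Section~\ref{sec:bridgeland}, with no strictly semistable objects and with ample Bayer--Macr\`i divisor, and $\X$ is the stack of all objects of the same class in the heart.
\end{enumerate}
\end{theorem}

The conclusion can be strengthened as well. Formula \eqref{WC} sees the Gromov--Witten cycle only after the contraction $c$. Theorem~\ref{thm:lift} lifts it, at each wall, to an identity that holds before contracting. As a result, the quasimap cycles and the $I$-function determine the Gromov--Witten cycle in the Chow group of the Kontsevich space $\M_{g,n}(\PP^N,d)$ itself. This refines the known statements for complete intersections and GIT quotients too. We assume throughout that $X$ is Deligne--Mumford, and we prove nothing when $X$ has positive-dimensional stabilizers.

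The proofs in \cite{CJR} and \cite{Zhou} localize on an auxiliary space that contains both theories. We instead push the virtual cycle forward to the stack of quasimaps to $\PP^N$ that are semistable on a wall. On that stack, \emph{every} Chow class satisfies a wall-crossing formula, whose correction terms are residues of its restrictions to the strata of rational tails (Proposition~\ref{prop:formal}). For the virtual cycle, the splitting axiom computes these restrictions, and the residues are the $\mu_\beta$.

\subsection{Related work}
Zhou's method has been carried over to $K$-theory \cite{ZZ}, to bundles of GIT quotients \cite{ST}, and to equivariant and twisted theories \cite{GZZ}. The two works closest to this one go beyond affine quotients. Nesterov \cite{Nes} treats moduli of sheaves of positive rank on a surface, and Hilbert schemes of points inside a perverse heart. He proves properness by sheaf-theoretic arguments and then applies Zhou's construction. Di Lorenzo and Inchiostro \cite{DI} construct proper spaces of $\epsilon$-stable quasimaps to global quotients with projective good moduli spaces, by reduction to \cite{CCK}. The properness statement in Theorem~\ref{thm:C}(1) is theirs when $\X$ is a global quotient.

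Several ideas used below have earlier sources. The stack of quasimaps on a wall appears in \cite{Zhou} and is studied by Stephens \cite{Ste}, and the two limits in Theorem~\ref{thm:B} are the orbit limits in Zhou's master space. The first and third conditions of that theorem are forms of $\Theta$-reductivity and S-completeness \cite{AHH}. The view of $c$ as a weighted blow-up goes back to \cite{MM}. Theorem~\ref{thm:lift} is an analogue of the blow-up formula \cite[Section 6.7]{Ful}, and for complete intersections the graph construction of \cite{CFK} also works with cycles before contraction.

\subsection{Plan of the paper}
Section~\ref{sec:defs} contains the definitions and the precise statements. We prove the properness criterion in Section~\ref{sec:proper} and apply it in Section~\ref{sec:targets}. Section~\ref{sec:PN} concerns only projective space and proves the identities for arbitrary cycles. In Section~\ref{sec:proof} we apply them to the virtual cycle.

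\section{Definitions and setup}\label{sec:defs}

We work over $\C$. Fix an affine scheme $S$ of finite type, which is a point when the target is compact. Chow groups have rational coefficients. We use them only for quotients of finite-type Deligne--Mumford stacks by linear algebraic groups, where they are defined as in \cite{EG}. (Bounded stacks of quasimaps carrying a relatively ample line bundle have this form: add a basis of sections of a high power.)

\subsection{Polarized stacks}
Let $\X$ be an algebraic stack with affine diagonal, locally of finite type over $S$. Let $X\subset\X$ be an open Deligne--Mumford substack that is proper over $S$. Let $L$ be a line bundle on $\X$ such that a power of $L|_X$ descends to an ample line bundle on the coarse space.

Consider a smooth curve $C$, a point $p\in C$, and a map $u\colon C\to\X$ sending $C\setminus p$ into $X$. By properness, $u|_{C\setminus p}$ extends uniquely to a representable map $u^{\reg}$ from a root stack of $C$ at $p$ to $X$. Choose a generator $s$ of a power $L^m$ near $u^{\reg}(p)$. The \emph{length}
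\[
\ell(p):=\tfrac1m\ord_p(u^*s)
\]
does not depend on the choice.

\begin{definition}\label{def:pol}
The triple $(\X,X,L)$ is a \emph{polarized stack} if $\ell(p)>0$ whenever $u(p)\notin X$. It is \emph{quasi-smooth} if $\X$ is given as the classical truncation of a derived stack that is smooth along $X$ and whose tangent complex $T_\X$ is perfect of amplitude $[-1,1]$.
\end{definition}

A polarized lci stack with $X$ smooth is quasi-smooth. This covers the targets of \cite{CJR} and \cite{Zhou}.

\begin{lemma}\label{lem:sections}
Let $\U\supset X$ be a quasi-compact open substack of a polarized stack. For some $m>0$ there are sections $x_0,\dots,x_N$ of $L^m$ over $\U$ whose common zero set is $\U\setminus X$.
\end{lemma}

\begin{proof}
A power of $L|_X$ is generated by finitely many sections. So it suffices to show that a power of any $s\in H^0(X,L^m)$ extends to a section vanishing on $\U\setminus X$.

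Let $\Spec A\to\U$ be a smooth cover trivializing $L$, and let $J\subset A$ be the radical ideal of the complement of $X$. Let $A'$ be the image of $A$ in the ring of functions on the preimage of $X$, and put $B=A'[s]$. Lengths are positive, so $s$ tends to zero along every curve approaching $V(J)$. Hence the closure of the graph of $s$ in $\PP^1_A$ meets $\PP^1_{A/J}$ only along the zero section. This closure is therefore $\Spec B$, the algebra $B$ is finite over $A$, and $s\in\sqrt{JB}$.

A power of $J$ kills $B/A'$, so for each $n$ a high power of $s$ lies in $J^nA'$. By the Artin--Rees lemma, $J^n\to J^nA'$ is bijective for $n\gg0$. Thus a power of $s$ has a unique extension lying in $J^n$. Uniqueness persists under flat base change, so the extension descends to $\U$.
\end{proof}

Replacing $(L,\epsilon)$ by $(L^m,\epsilon/m)$ does not change the stability condition below. So, once sections are chosen, we take $m=1$ and $N\ge1$. The length of a basepoint is then the common order of vanishing of the $x_i$. The map $X\to\PP^N\times S$ is proper and quasi-finite. We write $Z$ for its image and $H$ for the hyperplane class.

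\subsection{Quasimaps and their moduli}
We follow the conventions of \cite{AGV} for twisted curves. We write $\IX$ for the rigidified cyclotomic inertia stack of $X$, and $\br$ for the locally constant function on it that records the order of the cyclic group.

\begin{definition}
A \emph{quasimap} is a representable map $u$ from a prestable twisted curve to $\X$ that sends the generic points, nodes, and markings into $X$. The points sent outside $X$ are its \emph{basepoints}. Its \emph{class} $\beta\in\Hom(\mathrm{Pic}\,\X,\Q)$ records the degrees of pullbacks of line bundles, and $\deg\beta:=\beta(L)$. It is \emph{$\epsilon$-stable} if every basepoint has length at most $1/\epsilon$ and $\omega_{\log}\otimes u^*L^{\epsilon}$ is ample.
\end{definition}

Quasimaps of genus $g$ with $n$ markings form an algebraic stack $\fQ_{g,n}(\X)$, locally of finite type \cite{HR,Ols}. We denote the open substacks of $\epsilon$-stable quasimaps of a given class or degree by $\M^\epsilon_{g,n}(\X,\beta)$ and $\M^\epsilon_{g,n}(\X,d)$. For $\epsilon=\infty$ these parameterize twisted stable maps to $X$. There are evaluation maps $\ev_i$ to $\IX$, and $\cev_i$ denotes $\ev_i$ followed by inversion of the band. The classes $\psi_i$ are those of the coarse curve.

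\begin{lemma}\label{lem:sep}
The map from $\fQ_{g,n}(\X)$ to the stack of prestable curves that takes the coarse curve is separated and of Deligne--Mumford type.
\end{lemma}

\begin{proof}
Take two families over a discrete valuation ring with the same coarse curve $C$, and an isomorphism of their generic fibers over $C$. Suppose first that the generic fiber is smooth, and let $C^\circ$ be the complement of the basepoints of both families. Over $C^\circ$, each twisted curve is normal and finite over $C^\circ\times X$. It is therefore the normalization of $C^\circ\times X$ in the generic fiber, and the isomorphism extends over $C^\circ$. It is now defined away from finitely many regular points of the surface $C$, and it extends across these because $\X$ has affine diagonal.

In general, apply this to the normalization along the generic nodes. The gluing data at a node is an isomorphism between two points of the separated stack $\IX$ \cite[Section 5.2]{AGV}, so the extension respects it. Finally, the description by normalization shows that an automorphism of a quasimap over $C$ is determined at the generic points, where the stabilizers are finite.
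\end{proof}

Composing with the sections of Lemma~\ref{lem:sections} and passing to the coarse curve gives
\[
\rho\colon\fQ_{g,n}(\U)\to\fQ_{g,n}(\PP^N)\times S,
\]
where quasimaps to $\PP^N$ are those to $[\C^{N+1}/\C^*]$. This map preserves lengths and degrees, so $u$ is $\epsilon$-stable exactly when $\rho(u)$ is. In that case $\rho(u)$ lies in the closed substack $\M^\epsilon_{g,n}(Z,d)\subset\M^\epsilon_{g,n}(\PP^N,d)\times S$ where the sections satisfy the equations of $Z$. The maps $c$ and $b_{\vec\beta}$ of \cite[Section 3.2]{CFK0} preserve these substacks.

Suppose that $\X$ is quasi-smooth. Then $\fQ_{g,n}(\X)$ is the truncation of an open part of a derived mapping stack \cite{HLP}, with tangent complex $R\pi_*u^*T_\X$ relative to the smooth stack of twisted curves. On each fiber, $\mathcal H^{-1}(u^*T_\X)$ is a torsion subsheaf of a vector bundle, hence zero, and $\mathcal H^1(u^*T_\X)$ has finite support. So $R\pi_*u^*T_\X$ has amplitude $[0,1]$ and defines virtual cycles \cite{Man}. They are the usual ones for stable maps and for GIT quotients.

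\subsection{The $I$-function}
A \emph{based quasimap} is a one-pointed quasimap whose coarse curve is identified with $(\PP^1,\infty)$. We write $w$ for the coordinate on $\PP^1$. By Lemma~\ref{lem:sep}, based quasimaps of class $\beta$ form a separated Deligne--Mumford stack $\G_\beta$. The group $\C^*$ acts on it by rescaling $w$. Let $F_\beta$ be the fixed locus, and let $z$ be the equivariant class of the cotangent line at $\infty$. When $\X$ is quasi-smooth, $\deg\beta>0$, and $F_\beta$ is proper over $S$, set
\[
I_\beta(z):=\br\,\cev_{1*}\left(\frac{[F_\beta]^{\vir}}{e_{\C^*}(N^{\vir}_{F_\beta/\G_\beta})}\right)\in A^*(\IX)[z,z^{-1}],\qquad \mu_\beta(z):=[zI_\beta(z)]_+.
\]
Here $[\,\cdot\,]_+$ keeps the nonnegative powers of $z$. This is the definition of \cite{CCK,Zhou}. The $I$-function of \cite{CJR} is $z+\sum_\beta q^\beta zI_\beta$.

\subsection{The properness criterion}\label{sec:tangent}
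Let $u\colon C\to\X$ and $p$ be as in the definition of length. Shrink $C$ so that it has an \'etale coordinate $w$ vanishing only at $p$. For $r$ divisible by the order of the root stack on which $u^{\reg}$ is defined, consider the smooth surface
\[
\Sigma_r=\{(q,s,w')\in C\times\A^2 : w(q)=s^rw'\}.
\]
The map $u$ on $\{s\ne0\}$ and the map $u^{\reg}$ on $\{w'\ne0\}$ glue to a map $u(s^rw')$, defined away from the origin. We say that $p$ \emph{has a tangent} if, for some $r$, this map extends to $\Sigma_r$. An extension is unique because the diagonal is affine, so the condition is \'etale local.

The restriction of the extension to the line $s=0$ sends $\{w'\neq0\}$ to the single point $u^{\reg}(p)$. It completes to a based quasimap, the \emph{tangent} at $p$. A generator of $L^m$ at $u^{\reg}(p)$ pulls back to a section with divisor $m\ell(p)\{w'=0\}$ near that line, so the tangent has degree $\ell(p)$.

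\begin{theorem}\label{thm:proper}
Let $\X$ be a polarized stack and let $\epsilon>0$. The stacks $\M^\epsilon_{g,n}(\X,d)$ are proper over $S$ for all $g,n,d$ if and only if the following hold.
\begin{enumerate}
\item[(P1)] The stack $\coprod_{\deg\beta\le1/\epsilon}F_\beta$ is proper over $S$.
\item[(P2)] For every based quasimap $u$ of degree at most $1/\epsilon$, the based quasimaps $u(tw)$ have a limit as $t\to\infty$.
\item[(P3)] Every basepoint of length at most $1/\epsilon$ of a quasimap has a tangent.
\end{enumerate}
In this case, all quasimaps whose basepoints have length at most $1/\epsilon$ factor through one quasi-compact open $\U$, and $\rho$ is proper over the locus where the lengths are at most $1/\epsilon$.
\end{theorem}

Limits in a stack are allowed to exist after a finite base change. Note that the three conditions for $\epsilon$ imply them for all larger values.

\subsection{The wall-crossing formula}
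Let $\X$ be a quasi-smooth polarized stack whose spaces of $\epsilon$-stable quasimaps are proper over $S$. Fix $\U$ as in Theorem~\ref{thm:proper} and any sections as in Lemma~\ref{lem:sections}. Let $\gamma$ be a polynomial in $\psi_1,\dots,\psi_n$ and in classes pulled back from $A^*(\IX)$ by $\ev_1,\dots,\ev_n$.

\begin{theorem}\label{thm:main}
Let $d=\deg\beta$ and suppose $2g-2+n+\epsilon d>0$. In $A_*(\M^\epsilon_{g,n}(Z,d))$,
\begin{multline*}
\rho_*\big(\gamma\cap[\M^\epsilon_{g,n}(\X,\beta)]^{\vir}\big)=\\
\sum\frac1{k!}\,b_{\vec\beta*}c_*\rho_*\Big(\gamma\prod_{i=1}^k\ev_{n+i}^*\mu_{\beta_i}(-\psi_{n+i})\cap[\M^\infty_{g,n+k}(\X,\beta_0)]^{\vir}\Big).
\end{multline*}
The sum is over $k\ge0$ and $\beta=\beta_0+\dots+\beta_k$ with $0<\deg\beta_i\le1/\epsilon$ for $i\ge1$.
\end{theorem}

When the inequality fails there are no $\epsilon$-stable quasimaps. If $\X$ is the quotient by $\C^*$ of the cone over a complete intersection $Z$, then $\rho$ is the identity and we recover the theorem of \cite{CFK,CJR}.

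For the refinement, fix a positive integer $e\le1/\epsilon$. Put $\epsilon_-=1/e$ and $\epsilon_+=1/(e-1)$, with $1/0=\infty$. For $\deg\beta=e$, set
\[
D(z)=\prod_{j=1}^e(H+jz)^{N+1},\quad P_\beta(z)=D(z)I_\beta(z),\quad \nu_\beta(z,\psi)=\frac{P_\beta(z)-P_\beta(-\psi)}{z+\psi}.
\]
By Lemma~\ref{lem:tailclass} below, $P_\beta$ is a polynomial. For the quintic it is $\prod_{j=1}^{5e}(5H+jz)$. Let $\gl_k$ be the map that attaches a curve from $\M^{\epsilon_+}_{0,1}(\PP^N,e)$ at each of the last $k$ markings, and let $z_i$ be the cotangent class on the $i$th attached curve. Classes are pulled back to the source of $\gl_k$ by the flat projection. Let $c^!$ be the virtual pullback along the contraction from $\epsilon_+$-stable to $\epsilon_-$-stable quasimaps to $\PP^N$ (Section~\ref{sec:lift}).

\begin{theorem}\label{thm:lift}
Let $d=\deg\beta$ and suppose $2g-2+n+d/e>0$. In $A_*(\M^{\epsilon_+}_{g,n}(\PP^N,d)\times S)$,
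\begin{multline*}
c^!\rho_*\big(\gamma\cap[\M^{\epsilon_-}_{g,n}(\X,\beta)]^{\vir}\big)=\\
\sum\frac1{k!}\,\gl_{k*}\rho_*\Big(\gamma\prod_{i=1}^k\ev_{n+i}^*\nu_{\beta_i}(z_i,\psi_{n+i})\cap[\M^{\epsilon_+}_{g,n+k}(\X,\beta_0)]^{\vir}\Big).
\end{multline*}
The sum is over $k\ge0$ and $\beta=\beta_0+\dots+\beta_k$ with $\deg\beta_i=e$ for $i\ge1$.
\end{theorem}

The term $k=0$ is the $\epsilon_+$-stable cycle, and the other terms involve smaller degrees. One can therefore solve for this cycle, wall by wall, until $\epsilon_+=\infty$.

\begin{remark}\label{rem:ev}
Both theorems remain true, with the same proofs, if $\rho$ also records $\ev_1,\dots,\ev_n$ in the coarse space of $(\IX)^n$. In particular, they hold in homology with arbitrary cohomology classes as insertions.
\end{remark}

\section{Properness}\label{sec:proper}

The idea is that properness propagates across a wall, so that it can be deduced from the properness of the space of stable maps.

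\subsection{A criterion for equivariant maps}

\begin{lemma}\label{lem:chain}
Let $\C^*$ act on an affine scheme $V$ of finite type, and let $V^+$ be the closed set of points that have a limit as $t\to0$. Let $f\colon Q\to V$ be an equivariant map from a separated algebraic space, locally of finite type. Suppose that:
\begin{enumerate}
\item $f$ is proper over $V\setminus V^+$;
\item the fixed locus of $Q$ is proper over $V$;
\item for $q\in Q(\C)$, the orbit $t\cdot q$ has a limit as $t\to0$, or as $t\to\infty$, whenever $t\cdot f(q)$ does.
\end{enumerate}
Then $f$ is proper.
\end{lemma}

\begin{proof}
By (2), the fixed locus has an invariant quasi-compact open neighborhood. This neighborhood contains $f^{-1}(V^+)$ by (3), so $Q$ is of finite type by (1). Embed $Q$ as a dense open subspace of an algebraic space $\overline Q$ proper over $V$ \cite{CLO}. The action need not extend. Suppose $Q\ne\overline Q$. Then there is a smooth curve $B$, with an \'etale coordinate $s$ vanishing only at a point $0$, and a map $q\colon B\to\overline Q$ with $q^{-1}(Q)=B\setminus0$.

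Choose homogeneous generators of $\OO(V)$. Let $y_i$ be those that are not identically zero on $B$, with weights $m_i$ and orders of vanishing $n_i\ge0$ at $0$. Choose a smooth fan that contains the ray through $(0,1)$ and has support
\[
\{(a,a')\in\mathbb R^2 : a'\ge0,\ am_i+a'n_i\ge0\text{ for all }i\}.
\]
It defines a toric surface with torus coordinates $(t,s)$. Let $\Sigma$ be its pullback to $B$. The formula $h(t,s)=t\cdot q(s)$ defines a rational map $\Sigma\dashrightarrow\overline Q$ whose composite to $V$ is regular. Point blow-ups resolve $h$, so after subdividing the fan we may assume that $h$ is regular wherever two toric curves meet.

The toric curves over $s=0$ form a chain. Each consists of one $\C^*$-orbit and the points where it meets other toric curves. Let $\Sigma^\circ$ be the open set on which $h$ is regular with values in $Q$. It is invariant, and $h$ is equivariant on it. If $\Sigma^\circ$ meets a curve of the chain, then it contains the orbit, and by (3) and separatedness it contains the whole curve. So if $\Sigma^\circ$ meets the chain, it contains the chain, including the point $(t,s)=(1,0)$. This would contradict $q(0)\notin Q$.

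But $\Sigma^\circ$ does meet the chain. If some $m_i$ is negative, then one boundary ray has $a'>0$ and $am_i+a'n_i=0$ for such an $i$. The generic point of the corresponding curve maps to $\{y_i\ne0\}\subset V\setminus V^+$, over which $Q=\overline Q$. If no $m_i$ is negative, then $(1,0)$ spans a ray, and the curve $t=0$ meets the chain. Its general points map to the fixed locus of $Q$ by (3), so the meeting point does too by (2).
\end{proof}

\subsection{Sufficiency in Theorem \ref{thm:proper}}
Assume (P1)--(P3). By (P1), some quasi-compact open $\U\supset X$ contains the images of all fixed based quasimaps of degree at most $1/\epsilon$. Let $p$ be a basepoint of length at most $1/\epsilon$. Then $u(p)$ specializes to the value at $0$ of its tangent. By (P2), this value specializes to the value at $0$ of a fixed based quasimap. Hence $u(p)\in\U$. Choose sections on $\U$. The stacks $\M^\epsilon_{g,n}(\PP^N,d)$ are proper \cite{CFKM}, so it remains to prove the assertion about $\rho$.

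Let $U_{e,k}\subset\fQ_{g,n}(\PP^N)\times S$ be the open locus where all basepoints have length at most $e$ and at most $k$ of them have length $e$. We show that $\rho$ is proper over $U_{e,k}$ for $e\le1/\epsilon$. The proof is by induction on $e$ and then on $k$, for all $g$ and $n$ at once. Over $U_{1,0}$ there are no basepoints. There the claim follows from the properness of the space of twisted stable maps \cite[Theorem 1.4.1]{AV}, since adding markings gives a smooth cover by stable objects. For $e>1$ we have $U_{e,0}=\bigcup_kU_{e-1,k}$. So let $k\ge1$, and suppose that $\rho$ is proper over $U_{e,k-1}$.

\subsubsection{A local model}
Let $T$ be an affine scheme smooth over $U_{e,k}$, with curve $C$ and sections $x=(x_0,\dots,x_N)$. Let $p$ be a basepoint of length $e$ in the fiber over some point of $T$. We may replace $T$ by an \'etale neighborhood of this point. Near $p$, trivialize the line bundle, choose a relative \'etale coordinate $w$, and suppose that $x_0$ vanishes to order exactly $e$ at $p$.

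The equation $\partial_w^{e-1}x_0=0$ defines a section $\sigma$ of $C\to T$ through $p$, and any nearby basepoint of length $e$ lies on $\sigma$. The same reasoning applies at the other basepoints of length $e$. So, after shrinking $T$, each fiber has at most $k-1$ basepoints of length $e$ away from $\sigma$. Translate $w$ so that it vanishes on $\sigma$, and write
\[
x=\sum_{j<e}a_jw^j+w^e\tilde x,\qquad a_j\in\OO(T)^{N+1}.
\]
The zeroth entry $a_{e-1,0}$ is zero, and we may assume that $\tilde x_0$ is a unit along $\sigma$. Define
\[
V=\Spec\OO(T)[\tau,b_0,\dots,b_{e-1}]\big/\big(\tau^{e-j}b_j-a_j,\ b_{e-1,0}\big),
\]
where each $b_j$ is a vector of $N+1$ variables. Give $\tau$ weight $1$ and $b_j$ weight $j-e$. Then $V^+=\{b=0\}$ and $\{\tau\ne0\}=T\times\C^*$.

Blow up $C\times\A^1_\tau$ along $\sigma\times0$, and pull the resulting family of curves back to $V$. Dividing $x$ by the $e$th power of the equation of the exceptional divisor gives an equivariant family of quasimaps. In the charts $w=\tau w'$ and $\tau=ww''$, its sections are
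\[
\sum_{j<e}b_j(w')^j+(w')^e\tilde x\qquad\text{and}\qquad\sum_{j<e}b_j(w'')^{e-j}+\tilde x.
\]
Over $\tau\ne0$ this is the original family. Over $\tau=0$ the curve has an extra rational component of degree $e$, with coordinate $w'$. Since $b_{e-1,0}=0$, a basepoint of length $e$ on this component can only be at $w'=0$. For any $\tau$, the point $w'=0$ has length $e$ exactly when $b=0$. Hence $V\setminus V^+$ maps to $U_{e,k-1}$.

\subsubsection{The inductive step}
Pull $\rho$ back to $V$. By Lemma~\ref{lem:sep} the result is a separated Deligne--Mumford stack. Let $Q$ be its coarse space. It suffices to check the hypotheses of Lemma~\ref{lem:chain} for $Q\to V$, and we have just seen that (1) holds by induction.

Fixed points of $Q$ lie over $V^0=\{\tau=0,\ b=0\}$. Removing the extra component and marking the node gives a map from $V^0$ to the locus $U_{e,k-1}$ for $n+1$ markings. The pullback $Q'$ of $\rho$ along this map is proper over $V^0$. Every fixed point of $Q$ is in the image of the gluing map from $Q'\times_{\IX}\coprod_{\deg\beta=e}F_\beta$. So (2) follows from (P1).

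For (3), it is enough to extend the family of quasimaps to $\X$ with the prescribed coarse curve. Its image under $\rho$ is then the prescribed one, by Lemma~\ref{lem:sep} for $\PP^N$.

An orbit in $V$ has a limit as $t\to\infty$ exactly when $\tau=0$. The action then replaces the based quasimap $u(w')$ on the extra component by $u(tw')$ and leaves the rest unchanged. This has a limit by (P2), and the gluing at the node extends because $\IX$ is separated.

An orbit has a limit as $t\to0$ exactly when $b=0$. Over the closure of such an orbit, $w'=0$ is a basepoint of length $e$. Dividing by $(w')^e$ and marking this point gives a family in $U_{e,k-1}$. For $t\ne0$ we lift it to $\X$ by replacing $u$ with $u^{\reg}$ near the new marking. By induction, the lift extends over $t=0$ after a base change. Thus $u$ itself extends away from the single point $t=w'=0$. Near that point the family is $u(tw')$, up to a constant rescaling of $w'$, and (P3) extends it after a further base change. This completes the induction.

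\subsection{Necessity in Theorem \ref{thm:proper}}
Assume that all $\M^\epsilon_{g,n}(\X,d)$ are proper. Adding untwisted markings at $w=1$ and $w=2$ embeds the based quasimaps of degree $e\le1/\epsilon$ in $\M^\epsilon_{0,3}(\X,e)$. Choose $\U$ containing the images of all quasimaps in this space, and choose sections. The fixed based quasimaps form a closed subset of the preimage under $\rho$ of the complete family of monomials $aw^e$, $[a]\in\PP^N$. Degrees have bounded denominators, so only finitely many $e$ occur. This gives (P1).

For (P2), take the family $u(tw)$ on $\PP^1$. For (P3), take the constant family $u$ on the blow-up of $C\times\A^1$ at $(p,0)$, away from the central fiber. In both cases, for any choice of sections, the induced family of quasimaps to $\PP^N$ extends over the given central fiber, with lengths at most $1/\epsilon$. Indeed, the limit on $\PP^1$, or on the exceptional curve, is a monomial.

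Add three general untwisted markings through each component of the central fiber, and take the limit in the proper space of $\epsilon$-stable quasimaps to $\X$. Choose $\U$ containing the image of the completed family. Since the space of $\epsilon$-stable quasimaps to $\PP^N$ is separated, the coarse curve of the completed family is the given one. This proves (P2) and (P3), and Theorem~\ref{thm:proper} follows. \qed

\section{Targets beyond GIT}\label{sec:targets}

\subsection{Stacks with good moduli spaces}
Let $\X$ be of finite type with affine diagonal, and let $q\colon\X\to Y$ be a good moduli space with $Y$ projective over $S$. Let $L_0$ be a line bundle on $\X$. Its relative semistable locus $X$ consists of the points where some section of a positive power of $L_0$, defined locally on $Y$, is nonzero. Fix an ample line bundle $A$ on $Y$.

\begin{proposition}\label{prop:gms}
Suppose that $X$ is Deligne--Mumford. For any $\epsilon>0$ and all $m\gg0$, the triple $(\X,X,L_0\otimes q^*A^m)$ is a polarized stack satisfying \textup{(P1)--(P3)}.
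\end{proposition}

For large $m$, stability is independent of $m$. It asks that lengths be at most $1/\epsilon$ and that $\omega_{\log}\otimes u^*L_0^\epsilon$ be positive on the components contracted in $Y$.

\begin{proof}
\'Etale locally on $Y$ we have $\X=[W/G]$ with $W$ affine and $G$ reductive \cite[Theorem 4.12]{AHR}. Passing to the torsor of $L_0$ and enlarging the group, we may assume that $G=\mathrm{GL}_r\times\C^*$ and that $L_0$ comes from a character. Then $X=[W^{\mathrm{ss}}/G]$, and $W^{\mathrm{ss}}=W^{\mathrm s}$ because the stabilizers are finite. So $X$ is proper over $Y$, the bundle $L_0$ is relatively ample on it, and lengths are positive. Hence the triple is polarized for all $m\ge m_0$, say.

Quasimaps to a polarized stack have nonnegative degree. So if $m>m_0+1/\epsilon$, a quasimap of degree at most $1/\epsilon$ is contracted in $Y$, and (P1) and (P2) are \'etale local on $Y$. They may be checked on each irreducible component of $W$. There the spaces of quasimaps of a given degree are proper over the affine quotient, by \cite[Section 3.2]{CFKM} and \cite[Theorem 2.7]{CCK}, and the necessity part of Theorem~\ref{thm:proper} applies.

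For (P3), the composite of $u(s^rw')$ with $q$ extends over the origin, because it factors through $C$. So we may again assume $\X=[W/G]$. Vector bundles, and sections of affine morphisms, extend across a point of a smooth surface.
\end{proof}

\begin{example}
Let $J$ be the ideal of a smooth subvariety of codimension $r\ge2$ in a smooth projective variety $Y$. The extended blow-up $\X=[\Spec_Y(\bigoplus_{m\in\Z}J^m)/\C^*]$ of \cite{DI}, where $J^m=\OO_Y$ for $m\le0$, is smooth with good moduli space $Y$. The semistable locus of the tautological bundle $L_0$ is the blow-up $X$. For $\beta$ contracted in $Y$, the class $I_\beta$ is supported on the exceptional divisor and is homogeneous of degree $-(r-1)\beta(L_0)<0$. It thus involves only powers $z^j$ with $j\le-2$, and $\mu_\beta=0$. So for every smooth blow-up, \eqref{WC} holds with no correction terms.
\end{example}

\subsection{Bridgeland moduli spaces}\label{sec:bridgeland}
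Let $Y$ be a smooth projective variety. Let $\sigma=(Z_\sigma,\mathcal A)$ be a numerical stability condition on $D^b(Y)$ with the support property, such that $Z_\sigma$ takes values in $\Q[i]$. Then $\mathcal A$ is noetherian \cite{AP}. We make the two usual assumptions for the existence of moduli spaces: $\mathcal A$ has the generic flatness property, and its semistable objects of each class form a bounded family.

We use the following facts from \cite[Section 7]{AHH}. The stack $\mathfrak N$ of objects of $\mathcal A$ is algebraic and locally of finite type, with affine diagonal. Its $R$-points are the finitely presented flat $R$-module objects of $\mathrm{Ind}(\mathcal A)$. Maps $[\A^1/\C^*]\to\mathfrak N$ are Rees families of filtered objects. The stack is $\Theta$-reductive, so a filtration of the generic fiber of a family over a smooth curve extends. It is S-complete, so two families over a pointed smooth curve $(C,p)$ that are identified away from $p$ extend to a $\C^*$-equivariant family over $\Sigma_1$. Finally, the semistable objects of a given class have a proper good moduli space.

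Fix a class $v$ with $\im Z_\sigma(v)>0$ for which every semistable object is stable. Let $\X$ be the stack of objects of $\mathcal A$ of class $v$, rigidified by the scalar automorphisms, and let $X$ be its stable locus. Maps from smooth curves to $\X$ lift to $\mathfrak N$ by Tsen's theorem. Choose $\xi\in K(Y)$ such that $\theta:=\chi(\xi,-)$ is a positive multiple of $-\im(Z_\sigma(-)/Z_\sigma(v))$. Since $\theta(v)=0$, the line bundle $\det R\Hom(\xi,-)$ descends to a line bundle $L$ on $\X$. On $X$ it is a multiple of the Bayer--Macr\`i divisor \cite{BM}.

\begin{proposition}\label{prop:bridgeland}
If $L$ is ample on $X$, then $(\X,X,L)$ is a polarized stack satisfying \textup{(P1)--(P3)} for every $\epsilon$. It is quasi-smooth if $\Ext^{i}(E,E)=0$ for all $E\in\X$ and $i>2$, and $\Ext^2(E,E)=0$ for all $E\in X$.
\end{proposition}

\begin{proof}
The last assertion follows from the derived structure of \cite{TV}, whose tangent complex before rigidification is $R\Hom(E,E)[1]$.

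Let $E$ be stable, with an increasing filtration such that $E_n=0$ for $n\ll0$ and $E_n=E$ for $n\gg0$. Write $w=x/y$, and let $x$ act on $\bigoplus E_n$ by the inclusions. The graded $\C[x,y]$-module $(\bigoplus E_n)\otimes\C[y]$ defines a fixed based quasimap, which we call a \emph{Rees quasimap}. As a family on $\PP^1$ it is an iterated extension of the objects $(E_n/E_{n-1})\otimes\OO(-n)$, so its degree is
\begin{equation}\label{rees}
-\sum_nn\,\theta(E_n/E_{n-1})=\sum_n\theta(E_n).
\end{equation}
By stability, $\theta(E_n)$ is a positive integer unless $E_n$ is $0$ or $E$.

\emph{Positivity and \textup{(P3)}.} S-completeness, applied to $u$ and $u^{\reg}$, shows that every germ has a tangent and that the tangent is a Rees quasimap. So $\ell(p)$ is given by \eqref{rees}, and it is positive unless the filtration is trivial. In that case the origin of $\Sigma_1$ maps to $X$. Then so do the nearby points of $\{w'=0\}$, which means $u(p)\in X$.

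\emph{Condition \textup{(P2)}.} Let $\mathcal E$ be a family on $\PP^1$ whose fiber $E$ at $y=0$ is stable. Let $K_n\in\mathcal A$ be the zeroth cohomology object of the pushforward of $\mathcal E(n)$ to $Y$. Then $K=\bigoplus K_n$ is a graded $\C[x,y]$-module whose restriction to $\A^2\setminus0$ is the pullback of $\mathcal E$. By flatness, every nonzero linear form acts injectively on $K$. Also $E_n:=K_n/yK_{n-1}$ is a subobject of $E$, and $x$ induces inclusions $E_n\subset E_{n+1}$.

We claim that $K_n=0$ for $n\ll0$. We have $\sum_{n\le0}\im Z_\sigma(E_n)\le\im Z_\sigma(K_0)$. The function $\im Z_\sigma$ has discrete image and is positive on nonzero subobjects of $E$, so $E_n=0$ for $n\ll0$. For such $n$, the map $y\colon K_{n-1}\to K_n$ is an isomorphism, and the endomorphism $y^{-1}x-\lambda$ of $K_{n-1}$ is injective for every $\lambda\in\C$. Since $\mathrm{End}(K_{n-1})$ is finite-dimensional, a product of such endomorphisms is zero. This proves the claim.

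Let $n$ be minimal with $K_n\ne0$, so that $K_n=E_n$. The map $E_n\otimes\C[x,y](-n)\to K$ is injective modulo $y$. Since $y$ is injective on $K$, the map is itself injective, and $y$ is injective on its cokernel $K'$. Moreover $K'/yK'=\bigoplus_{m\ge n}E_m/E_n$, so we can repeat the argument with $K'$. The chain $(E_m)$ stabilizes because $\mathcal A$ is noetherian, and so the process ends. Thus $K$ is a finite iterated extension of objects $(E_m/E_{m-1})\otimes\C[x,y](-m)$. It is therefore flat and finitely presented, and it defines a map $[\A^2/\C^*]\to\mathfrak N$ extending $\mathcal E$. Composing with $(x,y)\mapsto(x,t^{-1}y)$ gives the required limit, which is the Rees quasimap of $(E_m)$.

\emph{Condition \textup{(P1)}.} A fixed based quasimap equals its own limit, so it is a Rees quasimap. Let its degree be $e$, and reindex so that $E_{-1}=0\ne E_0$. By \eqref{rees}, $E_e=E$ and $\theta(E_n)\le e$ for all $n$.

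The Harder--Narasimhan factors $G_i$ of $E_n$ have phase at most that of $E$. Hence $\theta(G_i)\ge0$ and $\im Z_\sigma(G_i)>0$, and the sums of these numbers are at most $e$ and $\im Z_\sigma(v)$. This leaves finitely many sequences $Z_\sigma(G_i)$ and, by the support property, finitely many sequences of classes. So the $E_n$ are extensions of boundedly many objects from bounded families, and the filtered objects that occur form a stack of finite type. By $\Theta$-reductivity this stack is universally closed over $X$. It surjects onto the separated stack $\coprod_{\deg\beta=e}F_\beta$, which is therefore proper.
\end{proof}

\begin{example}
Let $Y$ be an unnodal Enriques surface and $v$ a primitive class of odd rank. Let $\sigma$ be one of the standard stability conditions obtained by tilting, with rational parameters, generic for $v$, and with $\im Z_\sigma(v)>0$. The two assumptions on $\sigma$ hold by \cite{Toda,Nuer}, and $L$ is ample by \cite[Theorem 1.3]{Nuer}. Tensoring with $K_Y$ preserves $\sigma$, so Serre duality gives $\Ext^i(E,E)=0$ for $i>2$. For stable $E$, the space $\Ext^2(E,E)=\Hom(E,E\otimes K_Y)^\vee$ vanishes, because $E$ and $E\otimes K_Y$ are stable of the same phase and have different determinants. So Theorems~\ref{thm:main} and~\ref{thm:lift} apply to these smooth moduli spaces, whose canonical bundles are torsion, for every $\epsilon$.
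\end{example}

\section{Cycles of quasimaps to projective space}\label{sec:PN}

Fix $e\ge1$ and $g,n,d$ with $2g-2+n+d/e>0$. From now on, a \emph{tail} is an unmarked smooth rational component of degree $e$ that meets the rest of the curve in one point. By the inequality, distinct tails are disjoint.

\subsection{The stack on the wall}
For $k\ge0$, consider quasimaps to $\PP^N$ of genus $g$ and degree $d-ke$ with $n+k$ markings. Let $\fP_k$ be the stack of those whose basepoints have length at most $e$ and for which $\omega_{\log}\otimes L^{1/e}$ is positive on every component other than a tail. It is of finite type, and it is empty for $k\gg0$. It has two proper Deligne--Mumford open substacks,
\[
\fP_k^-=\M^{\epsilon_-}_{g,n+k}(\PP^N,d-ke)\qquad\text{and}\qquad\fP_k^+=\M^{\epsilon_+}_{g,n+k}(\PP^N,d-ke).
\]
The first is the locus with no tail, and the second is the locus with no basepoint of length $e$.

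Over the smooth stack of such curves with line bundles, the tails sweep out a Cartier divisor $\mathcal R$ in the universal curve. The bundle $L(e\mathcal R)$ and its sections descend to the curve obtained by contracting the tails. This defines $c\colon\fP_k\to\fP_k^-$, which is the identity on $\fP_k^-$. The map $b\colon\fP_{k+1}^-\to\fP_k^-$ replaces the last marking by a basepoint of length $e$. Its image is $\fP_k^-\setminus\fP_k^+$. Put $p_k=b^k\circ c\colon\fP_k\to\fP_0^-$.

To keep track of supports, fix a scheme $S'$ of finite type and a closed substack $\mathcal Z\subset\fP_0^-\times S'$. We replace each $\fP_k$ by the preimage of $\mathcal Z$ in $\fP_k\times S'$, without changing the notation. All operations below commute with enlarging $\mathcal Z$.

\subsection{Tails}
Let $\T$ be the stack of one-pointed quasimaps to $\PP^N$ of degree $e$ with smooth rational source. Evaluation at the marking maps $\T$ to $\PP^N$. Let $z$ be the cotangent class at the marking. Let $\mathcal K\cong\PP^N\times B\C^*$ be the closed substack where there is a basepoint of length $e$, and let $\T^+=\M^{\epsilon_+}_{0,1}(\PP^N,e)$ be its complement. We expand rational functions in powers of $z^{-1}$. Note that $D(z)/z$ is a polynomial, since $H^{N+1}=0$.

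\begin{lemma}\label{lem:tails}
Let $\mathfrak S$ be a stack over $\PP^N$.
\begin{enumerate}
\item Flat pullback gives $A_*(\mathfrak S\times_{\PP^N}\T)=A_*(\mathfrak S)[z]$.
\item Let $\pi_*f$ be the pushforward to $\mathfrak S$ of the restriction of $f(z)$ to $\mathfrak S\times_{\PP^N}\T^+$. Then $\pi_*f$ is the coefficient of $z^{-1}$ in $zf(z)/D(z)$.
\item For $a\in A_*(\mathfrak S)$, the pullback of $a$ to $\mathfrak S\times_{\PP^N}\mathcal K$ pushes forward to $aD(z)/z$.
\end{enumerate}
\end{lemma}

\begin{proof}
A based quasimap to $\PP^N$ is a vector of polynomials $a_ew^e+\dots+a_0$ with $a_e\ne0$, up to a scalar. These form a vector bundle $\G$ over $\PP^N$. The coefficient $a_{e-j}$ contributes $N+1$ equivariant Chern roots $H+jz$, so the Euler class of $\G$ is $D(z)$. The stack $\T$ is the quotient of $\G$ by the affine transformations of $w$.

Pull back to the affine bundle over $\PP^N$ of projections $\lambda\colon\C^{N+1}\to\C a_e$. This does not change Chow groups. Each orbit of the translations now contains exactly one point with $\lambda(a_{e-1})=0$. So $\T$ becomes $[\G'/\C^*]$ for a subbundle $\G'$ with Euler class $D(z)/z$, and $\mathcal K$ becomes its zero section. The three statements are now homotopy invariance, the Segre class formula for a weighted projective bundle, and the formula for the class of a zero section.
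\end{proof}

Attaching a tail at the last marking gives a finite map
\[
\gl\colon\fP_{k+1}\times_{\PP^N}\T\to\fP_k
\]
with image $\fP_k\setminus\fP_k^-$. If $\pr$ denotes the projection to $\fP_{k+1}$, then
\begin{equation}\label{cgl}
c\circ\gl=b\circ c\circ\pr.
\end{equation}
In the smooth stack of curves with degrees assigned to their components, the curves with a tail form a normal crossings divisor, and $\gl$ is the base change of its normalization. So there is a Gysin map
\[
\gl^!\colon A_*(\fP_k)\to A_*(\fP_{k+1})[z].
\]
Write $\psi$ for the cotangent class at the last marking of $\fP_{k+1}$. The fiber product of $\gl$ with itself has two parts, according to whether the two chosen tails are equal or distinct. The excess intersection formula gives
\begin{equation}\label{self}
\gl^!\gl_*f=-(z+\psi)f+\gl_*\gl^!f.
\end{equation}
In the last term, $\gl^!$ acts on the coefficients of $f$ and splits off a second tail, and $\gl_*$ then attaches the first. We use the same convention throughout: when an operator that removes a marking is moved past one that adds a marking, it still removes the original one.

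\subsection{Wall-crossing for an arbitrary cycle}
Define
\[
\Delta\colon A_*(\fP_k)\to A_*(\fP_{k+1}),\qquad\Delta\alpha=\left[\frac{z\,\gl^!\alpha}{D(z)}\right]_+\bigg|_{z=-\psi}.
\]
The map $\gl^!$ lowers dimension by one, $\T\to\PP^N$ has relative dimension $e(N+1)-2$, and $D(z)/z$ has degree $e(N+1)-1$. Hence $\Delta$ preserves dimension.

We also need an operator that creates a basepoint. Let $\mathfrak B$ be the stack of objects of $\fP_k$ together with a smooth point $p$ such that the sections vanish on the divisor $ep$. It is finite over $\fP_k$. Replace $L$ by $L(-ep)$ and mark $p$. If $p$ lies on a tail, this leaves a component of degree zero with two special points, which we contract. The result is an object of $\fP_{k+1}$. Conversely, the curve is recovered by allowing one such component to sprout at the last marking. Thus
\[
\mathfrak B\cong\fP_{k+1}\times[\A^1/\C^*],
\]
where the universal curve is blown up along the last marking over the origin, and the coordinate on $\A^1$ smooths the new node. Let $B\colon A_*(\fP_{k+1})\to A_*(\fP_k)$ be flat pullback to $\mathfrak B$ followed by pushforward. By construction,
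\begin{equation}\label{Bres}
(Ba)|_{\fP_k^+}=0,\qquad(Ba)|_{\fP_k^-}=b_*(a|_{\fP_{k+1}^-}).
\end{equation}

\begin{lemma}\label{lem:comm}
For $f\in A_*(\fP_{k+1})[z]$ and $a\in A_*(\fP_{k+1})$,
\[
\Delta\gl_*f=\gl_*\Delta f-\pi_*f,\qquad\Delta Ba=B\Delta a+a.
\]
\end{lemma}

\begin{proof}
The classes $H$ and $\psi$ at one marking are unaffected by attaching a tail or creating a basepoint at another. Also, for any Laurent series $h$ in $z^{-1}$, the value of $[h]_+$ at $z=-\psi$ is the coefficient of $z^{-1}$ in $h/(z+\psi)$. The first identity now follows from \eqref{self} and Lemma~\ref{lem:tails}(2).

For the second, the pullback of $\gl$ to $\mathfrak B$ has two parts. On the first, $p$ is not on the chosen tail. This part is the flat pullback of the gluing map for $\fP_{k+1}$, and it contributes $B\gl^!a$ to $\gl^!Ba$. On the second, $p$ is on the chosen tail. This part is the divisor $\fP_{k+1}\times B\C^*$, which maps isomorphically onto $\fP_{k+1}\times_{\PP^N}\mathcal K$. By Lemma~\ref{lem:tails}(3),
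\[
\gl^!Ba=B\gl^!a+aD(z)/z,
\]
and the identity follows.
\end{proof}

\begin{proposition}\label{prop:formal}
For every $\alpha\in A_*(\fP_k)$, the following holds in $A_*(\mathcal Z)$:
\[
p_{k*}\big(\alpha|_{\fP_k^-}\big)=\sum_{j\ge0}\frac1{j!}\,p_{k+j*}\big((\Delta^j\alpha)|_{\fP_{k+j}^+}\big).
\]
\end{proposition}

\begin{proof}
Call the two sides $\Psi(\alpha)$ and $\Phi(\alpha)$. The maps $p_k$ are invariant under permutations of the last $k$ markings, so we may reorder these freely. We use descending induction on $k$.

Proper surjections are surjective on rational Chow groups. So, by excision and \eqref{Bres}, the group $A_*(\fP_k)$ is spanned by classes of three kinds: those of the form $\gl_*f$, those of the form $Ba$, and the classes $[\overline V]$, where $\overline V$ is the closure of an integral closed substack $V\subset\fP_k^-$ not contained in the image of $b$.

Let $\alpha=\gl_*f$, so that $\Psi(\alpha)=0$. The operators $\Delta$ and $\pi_*$ commute, so Lemma~\ref{lem:comm} gives
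\[
\Delta^j\alpha=\gl_*\Delta^jf-j\,\Delta^{j-1}\pi_*f,
\]
up to reordering markings in each term. The preimage of $\fP^+_{k+j}$ under $\gl$ is $\fP^+_{k+j+1}\times_{\PP^N}\T^+$. Hence, by \eqref{cgl}, the first terms contribute $\Phi(\pi_*f)$ to $\Phi(\alpha)$. The second terms contribute $-\Phi(\pi_*f)$, and so $\Phi(\alpha)=0$.

Let $\alpha=Ba$. In the same way, $\Delta^j\alpha=B\Delta^ja+j\,\Delta^{j-1}a$. By \eqref{Bres}, we get $\Phi(\alpha)=\Phi(a)$ and $\Psi(\alpha)=\Psi(a)$. These are equal by induction.

Finally, let $\alpha=[\overline V]$. The map $c$ takes $\overline V$ into $V$, and it takes $\overline V\cap\fP_k^+$ birationally onto $V$. So the term $j=0$ of $\Phi(\alpha)$ equals $\Psi(\alpha)$. For $j\ge1$, the class $\Delta^j\alpha$ comes from the preimage of $V$ under $b^j\circ c$, because $\Delta$ is defined with supports. Its pushforward to $\fP_k^-$ therefore comes from the intersection of $V$ with the image of $b$. The class has dimension $\dim V$ and this intersection has smaller dimension, so the pushforward is zero.
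\end{proof}

\subsection{The identity before contraction}\label{sec:lift}
Here we take $\mathcal Z$ to be the whole space. Each $\fP_k$ is open in the space of sections of $L^{\oplus N+1}$ over a smooth stack of curves with line bundles (times $S'$), and so has a derived structure. The maps $c$, $b$, and $\gl$ are induced by universal constructions over these smooth stacks. They, and the identity \eqref{cgl}, therefore make sense for the derived stacks.

On each fiber, $H^1(C,L)\to H^1(C,L(e\mathcal R))$ is surjective. Indeed, both groups may be computed on the complement of the tails, where the map of sheaves has torsion cokernel. Hence $c$ is a quasi-smooth morphism, and so is $b$ for the same reason. We obtain virtual pullbacks $c^!$ and $b^!$, by applying \cite{Man} to the approximations used in \cite{EG}. Functoriality and \eqref{cgl} give
\begin{equation}\label{constant}
\gl^!c^!=\pr^*c^!b^!.
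\end{equation}
In other words, $\gl^!c^!a$ does not involve $z$.

Let $\gl_j^!\colon A_*(\fP_k)\to A_*(\fP_{k+j})[z_1,\dots,z_j]$ and $\gl_{j*}$ be the $j$-fold iterates. Let $\partial_i$ be the divided difference $f\mapsto(f(z)-f(-\psi))/(z+\psi)$ at the $i$th tail.

\begin{proposition}\label{prop:lift}
For every $\alpha\in A_*(\fP_k)$,
\[
c^!\big(\alpha|_{\fP_k^-}\big)=\sum_{j\ge0}\frac1{j!}\,\gl_{j*}\,\partial_1\cdots\partial_j\,\gl_j^!\alpha.
\]
\end{proposition}

\begin{proof}
Call the right side $\Pi(\alpha)$. Since $c$ is the identity on $\fP_k^-$, excision gives $\alpha=c^!a+\gl_*f$ with $a=\alpha|_{\fP_k^-}$. By \eqref{constant}, $\partial_1$ kills $\gl_j^!c^!a$ for $j\ge1$, so $\Pi(c^!a)=c^!a$.

Now expand $\gl_j^!\gl_*f$ by \eqref{self}. There is one term in which the attached tail differs from all $j$ chosen tails, and these terms contribute $\gl_*\Pi(f)$ in total. There are $j$ terms in which it is one of them. As $\partial((z+\psi)h)=h$, these contribute $-\gl_*\Pi(f)$ in total. Hence $\Pi(\gl_*f)=0$.
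\end{proof}

\begin{remark}
Since $N\ge1$, we have $[z/D(z)]_+=0$. It follows that $\pi_*\partial\,\gl^!=\Delta$. So restricting the right side of Proposition~\ref{prop:lift} to $\fP_k^+$ and pushing forward gives the right side of Proposition~\ref{prop:formal}, term by term.
\end{remark}

\section{Proof of Theorems \ref{thm:main} and \ref{thm:lift}}\label{sec:proof}

Let $\X$ be as in these theorems and let $e\le1/\epsilon$. Take $S'=S$, or its product with the coarse space of $(\IX)^n$ for Remark~\ref{rem:ev}. Let $\mathcal Z$ be the locus defined by the equations of $Z$, or the whole space for Theorem~\ref{thm:lift}. Let $\fQ_{k,\beta}$ be the open substack of quasimaps to $\X$ of class $\beta$ that $\rho$ sends into $\fP_k$. By Theorem~\ref{thm:proper}, $\rho\colon\fQ_{k,\beta}\to\fP_k$ is proper, and only finitely many classes occur. The preimages of $\fP_k^\pm$ are the spaces of $\epsilon_\pm$-stable quasimaps.

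\subsection{The contribution of a tail}
For $\deg\beta=e$, let $\T_\beta$ be the stack of one-pointed quasimaps to $\X$ of class $\beta$ with smooth rational source. By Theorem~\ref{thm:proper}, the map $\phi=(\cev_1,\rho)\colon\T_\beta\to\IX\times_{\PP^N}\T$ is proper.

\begin{lemma}\label{lem:tailclass}
We have $\br\,\phi_*[\T_\beta]^{\vir}=D(z)I_\beta(z)$. In particular, $P_\beta(z)$ lies in $A^*(\IX)[z]$.
\end{lemma}

\begin{proof}
Pull back along the affine bundle $[\G/\C^*]\to\T$. Then $\phi$ becomes the equivariant map $\G_\beta\to\IX\times_{\PP^N}\G$, and $[\T_\beta]^{\vir}$ becomes the equivariant virtual cycle of $\G_\beta$. By virtual localization, this cycle is the pushforward of $[F_\beta]^{\vir}/e_{\C^*}(N^{\vir})$. (We use the formula of \cite{GP} in the form of \cite{AKLPR}, which needs no global embedding or resolution.) The locus $F_\beta$ maps to the zero section of $\G$, whose class is $D(z)$.
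\end{proof}

\begin{lemma}\label{lem:split}
Let $\gamma$ be a polynomial in cotangent and evaluation classes at the $n+k$ markings. Then
\[
\gl^!\rho_*\big(\gamma\cap[\fQ_{k,\beta}]^{\vir}\big)=\sum_{\substack{\beta'+\beta''=\beta\\ \deg\beta''=e}}\rho_*\big(\gamma\,\ev_{n+k+1}^*P_{\beta''}(z)\cap[\fQ_{k+1,\beta'}]^{\vir}\big).
\]
\end{lemma}

\begin{proof}
A twisted curve with a chosen tail is the pushout of its two parts along the gerbe at the node, and the node maps to $X$. So the stack of quasimaps with a chosen tail is
\[
\coprod_{\beta'+\beta''=\beta}\fQ_{k+1,\beta'}\times_{\IX}\T_{\beta''},
\]
with the fiber product taken along $\ev_{n+k+1}$ and $\cev_1$. The normalization sequence for $u^*T_\X$ makes the obstruction theories compatible with the diagonal $\delta$ of the smooth stack $\IX$. Hence the Gysin pullback of $[\fQ_{k,\beta}]^{\vir}$ along the boundary of the stack of \emph{twisted} curves is
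\[
\sum\delta^!\big([\fQ_{k+1,\beta'}]^{\vir}\times[\T_{\beta''}]^{\vir}\big).
\]
This is the splitting axiom of \cite[Sections 5.2 and 5.3]{AGV}. Its proof needs the target to be smooth and Deligne--Mumford only near the node.

The smoothing parameter of the coarse node is the $\br$th power of that of the twisted node, so $\gl^![\fQ_{k,\beta}]^{\vir}$ is $\br$ times this class. Push it forward, first along $\phi$ and then along $\rho$. Gysin maps commute with proper pushforward, so Lemma~\ref{lem:tailclass} gives the formula.
\end{proof}

\subsection{Crossing the walls}
Put $\alpha=\rho_*(\gamma\cap[\fQ_{0,\beta}]^{\vir})$. Applying Lemma~\ref{lem:split} $k$ times gives
\begin{equation}\label{iterated}
\gl_k^!\alpha=\sum\rho_*\Big(\gamma\prod_{i=1}^k\ev_{n+i}^*P_{\beta_i}(z_i)\cap[\fQ_{k,\beta_0}]^{\vir}\Big),
\end{equation}
summed over $\beta=\beta_0+\dots+\beta_k$ with $\deg\beta_i=e$ for $i\ge1$. Insert \eqref{iterated} into Proposition~\ref{prop:lift} and restrict to $\fP_0^+$. This proves Theorem~\ref{thm:lift}.

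Since $[zP_\beta(z)/D(z)]_+=\mu_\beta(z)$, the class $\Delta^k\alpha$ is given by \eqref{iterated} with each $P_{\beta_i}(z_i)$ replaced by $\mu_{\beta_i}(-\psi_{n+i})$. Proposition~\ref{prop:formal} therefore says that
\begin{multline}\label{onewall}
\rho_*\big(\gamma\cap[\M^{\epsilon_-}_{g,n}(\X,\beta)]^{\vir}\big)=\\
\sum\frac1{k!}\,b^k_*c_*\rho_*\Big(\gamma\prod_{i=1}^k\ev_{n+i}^*\mu_{\beta_i}(-\psi_{n+i})\cap[\M^{\epsilon_+}_{g,n+k}(\X,\beta_0)]^{\vir}\Big).
\end{multline}

Now suppose $2g-2+n+\epsilon d>0$, and let $e_0=\lfloor1/\epsilon\rfloor$. Then $\epsilon$-stability is the same as $(1/e_0)$-stability. Apply \eqref{onewall} for $e=e_0,e_0-1,\dots,1$ in turn, absorbing the factors $\mu_{\beta_i}$ into $\gamma$ at each step. This is allowed because $2g-2+n+d/e$ is the same for all terms of \eqref{onewall} and does not decrease when $e$ does.

A term with $k_e$ new markings of degree $e$, for each $e$, appears with coefficient $\prod_e1/k_e!$. This is $1/k!$ times the number of ways to order the degrees of the $k=\sum k_e$ new markings. The composite of the maps $b^{k_e}\circ c$ turns the new markings into basepoints and contracts the maximal unmarked rational trees of total degree at most $1/\epsilon$. So it agrees on points with $b_{\vec\beta}\circ c$, and it induces the same map on rational Chow groups. This proves Theorem~\ref{thm:main}. \qed

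\subsection{The mirror theorem}
As in \cite{Zhou}, the genus-zero case places the $I$-function on the Lagrangian cone of $X$, in degrees at most $1/\epsilon$.

\begin{corollary}
Under the hypotheses of Theorem~\ref{thm:main} on $\X$, for $0<\deg\beta\le1/\epsilon$,
\[
zI_\beta(z)=\mu_\beta(z)+\sum\frac{\br}{k!}\,\cev_{1*}\left(\frac{\prod_{i=1}^k\ev_{1+i}^*\mu_{\beta_i}(-\psi_{1+i})}{z-\psi_1}\cap[\M^\infty_{0,1+k}(\X,\beta_0)]^{\vir}\right).
\]
The sum is over $\beta=\beta_0+\dots+\beta_k$ with $\deg\beta_i>0$ for $i\ge1$, and unstable terms are zero.
\end{corollary}

\begin{proof}
Let $e=\deg\beta$. By Lemmas~\ref{lem:tails}(2) and~\ref{lem:tailclass},
\[
zI_\beta(z)-\mu_\beta(z)=\br\,\cev_{1*}\left(\frac{[\M^{\epsilon_+}_{0,1}(\X,\beta)]^{\vir}}{z-\psi_1}\right).
\]
Apply Theorem~\ref{thm:main} for the parameter $\epsilon_+$, in the form of Remark~\ref{rem:ev}.
\end{proof}

\end{document}
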